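# The strong monodromy conjecture in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the strong monodromy conjecture for every regular function on a smooth threefold, in its motivic, topological and $p$-adic forms. The proof also gives the multivariable conjecture for Bernstein–Sato ideals. In any dimension, we show that every boundary divisor of the log canonical modification produces a Bernstein–Sato root. In dimension three, we then make this modification locally toric by extracting only divisors that produce roots.

## 1. Introduction

Let $k$ be a subfield of $\mathbb C$; we regard $p$-adic fields as such subfields. Let $X$ be a smooth $k$-variety of dimension $n$, and $F=(f_1,\dots,f_r)$ a tuple of nonzero regular functions. Put
$$f=f_1\cdots f_r,\qquad D=\{f=0\}_{\rm red},\qquad U=X\setminus D .$$
The *Bernstein–Sato ideal* $B_F$ consists of the $b\in k[s_1,\dots,s_r]$ such that $b(s)F^s\in\mathscr D_X[s]\,fF^s$ locally on $X$. Its zero locus is $Z(B_F)\subset\mathbb C^r$. For $r=1$ it is generated by the $b$-function $b_f$.

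For a prime divisor $S$ over $X$ on which $f$ vanishes, let $\nu_S$ be its log discrepancy over $X$, and put
$$N_S=(\operatorname{ord}_Sf_j)_j,\qquad \ell_S(s)=\nu_S+N_S\cdot s .$$
Call a form $\ell=\nu+N\cdot s$, with $\nu\in\mathbb Z_{>0}$ and $0\ne N\in\mathbb Z_{\ge0}^r$, **good** if $\{\ell=0\}\subset Z(B_F)$. Call $S$ good if $\ell_S$ is good. For $r=1$ this means $b_f(-\nu_S/N_S)=0$.

Log resolutions are taken to be projective and to be isomorphisms where $f\neq 0$. Let $\rho:\tilde X\to X$ be one, with $E=\rho^{-1}(D)_{\rm red}=\sum E_i$ and open strata $E_I^\circ$. Let $\mathcal M_k=K_0(\mathrm{Var}_k)[\mathbb L^{-1}]$. For constructible $W\subset X$, the zeta functions of Denef and Loeser [DL1, DL2] are
$$Z^{\rm mot}_W=\mathbb L^{-n}\sum_I[E_I^\circ\cap\rho^{-1}W]\prod_{i\in I}\frac{(\mathbb L-1)\mathbb L^{-\nu_i}T^{N_i}}{1-\mathbb L^{-\nu_i}T^{N_i}}\in\mathcal M_k[[T_1,\dots,T_r]],\tag{1.1}$$
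$$Z^{\rm top}_W=\sum_I\chi(E_I^\circ\cap\rho^{-1}W)\prod_{i\in I}\ell_i(s)^{-1}.$$

**Theorem A.** *Let $n=3$.*

1. *There is a finite product $\Pi$ of factors $1-\mathbb L^{-\nu}T^N$, with $\nu+N\cdot s$ good, such that $\Pi\cdot Z_W^{\rm mot}\in\mathcal M_k[T]$.*
2. *The polar locus of $Z^{\rm top}_W$ lies in $Z(B_F)$.*
3. *Let $k$ be any finite extension of $\mathbb Q_p$, with residue field $\mathbb F_q$, and let $X=\mathbb A^3$. For every Schwartz–Bruhat function $\Phi$ and all characters $\chi_j$ of $\mathcal O_k^\times$, the Igusa zeta function*
$$\int_{k^3}\Phi\prod_j\chi_j(\operatorname{ac}f_j)\,|f_j|^{s_j}\,|dx|$$
*is a Laurent polynomial in the $q^{-s_j}$ divided by a product of factors $1-q^{-\ell(s)}$ with $\ell$ good.*

For $r=1$ this is the strong monodromy conjecture of Igusa and Denef–Loeser in dimension three. There is no hypothesis on the singularities or on $p$. For general $r$ it is the multivariable conjecture of [Bu]. Shrinking $X$ gives the local versions.

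By the theorems of Malgrange and Kashiwara, Theorem A implies the eigenvalue form of the conjecture. For general $r$, by [BVWZ, W1], it implies that the polar hyperplanes exponentiate into the support of Sabbah's Alexander complex.

The first step of the proof works in every dimension. The *log canonical modification* of $(X,D)$ is the projective birational morphism $Y^c\to X$ such that $(Y^c,E^c)$ is log canonical (lc) and $K_{Y^c}+E^c$ is ample over $X$. Here $E^c$ is the strict transform of $D$ plus the reduced exceptional divisor.

**Theorem B.** *For every $n$, every component of $E^c$ is good.*

### Previous results

For $n=2$ the strong conjecture goes back to Loeser [L1]; see [Ta] for tuples. In higher dimension it is known for hyperplane arrangements (Davis–Yang [DY], Wu [W2]) and for Newton nondegenerate polynomials under nonresonance conditions [L2]. It is also known for some homogeneous polynomials [BV, Sa], and for the poles that Budur–Shi–Zuo call remarkable [BSZ].

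For arbitrary $f$, it is known for poles of order $n$ (Nicaise–Xu [NX]) and of order $n-1$ (Esterov [Es]). For $n=3$ this left the simple poles. There even the eigenvalue form was known only for special classes, such as superisolated, Lê–Yomdin and nondegenerate singularities [ACLM, AGGL, LV].

Theorem A is the main new result. We do not treat the orders of poles.

### Method

Instead of proving that bad candidate poles cancel, we avoid creating them. Start from a small $\mathbb Q$-factorialization of $Y^c$. After finite covers and harmless extractions, only two kinds of non-toric points remain: one-parameter smoothings of Du Val singularities, and two-parameter smoothings of a node. We blow these up explicitly, and show that each new divisor is good by computing a period. At a node the period is taken over a relative cycle, so a global argument is needed. This is Proposition 2.2.

Several ideas come from earlier work. Veys [Ve] read off the poles for plane curves from the lc model. Detecting roots by periods is due to Malgrange and Loeser. Logarithmic Akizuki–Nakano vanishing is used to produce roots in [W2] and [BSZ]. Theorem B is a result of that kind, and we claim no priority for cases it shares with those papers.

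### Conventions

Shrinking $X$ can only shrink $Z(B_F)$, and the zeta functions are additive in $W$. So we assume that $X$ is affine with étale coordinates $x_1,\dots,x_n$, and write $dx=dx_1\wedge\dots\wedge dx_n$.

A form is good as soon as all its rational zeros lie in $Z(B_F)$. If $a\in\mathbb Q^r\setminus Z(B_F)$, there is a finite expression
$$F^s=\sum_\gamma\partial^\gamma(g_\gamma\, fF^s),\qquad g_\gamma\in\mathcal O(X)[s][1/b],\quad b(a)\ne0 .\tag{1.2}$$

We use three results of the minimal model program over fields of characteristic zero [OX; K1, 1.32–1.37].

* The lc modification exists and is unique. In particular it is an isomorphism over $U$.
* A klt pair has a small projective $\mathbb Q$-factorialization.
* An lc pair has a projective crepant $\mathbb Q$-factorial dlt modification, in which all exceptional divisors have coefficient one.

## 2. Roots from nef divisors

Let $V$ be smooth of dimension $m$ and projective over $X$, with a simple normal crossing (snc) divisor $\Delta$. Let $A$ be an ample $\mathbb Q$-divisor with $\lceil A\rceil-A$ supported on $\Delta$. Since $X$ is affine, relative logarithmic Akizuki–Nakano vanishing [AMPW, §2.1] says
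$$H^q\big(V,\Omega^p_V(\log\Delta)(\lceil A\rceil-\Delta)\big)=0\qquad(p+q>m).\tag{2.1}$$

Let $\xi_1,\dots,\xi_n$ be variables, and let $\vartheta$ denote the pullback of $\sum\xi_i\,dx_i$.

**Proposition 2.1.** *Let $\nabla$ be any integrable connection on $\mathcal O_V(-\lceil A\rceil)$ with logarithmic poles along $\Delta$. Put*
$$C=\big(\Omega_V^\bullet(\log\Delta)(-\lceil A\rceil)[\xi],\ \nabla+\vartheta\wedge\big).$$
*Then $\mathbb H^i(V,C)=0$ for $i<m$, and the natural map*
$$H^0\big(V,\Omega^m_V(\log\Delta)(-\lceil A\rceil)\big)\to\mathbb H^m(V,C)$$
*is injective.*

*Proof.* Let $C_j^p\subset C^p$ consist of the polynomials of degree at most $j+p-m$ in $\xi$. These form an exhaustive filtration by subcomplexes. We have $C_{-1}=0$, and $C_0$ is the sheaf $\Omega^m_V(\log\Delta)(-\lceil A\rceil)$ placed in degree $m$. The associated graded complex $K$ has the same terms as $C$, with differential $\vartheta\wedge$. By the long exact sequences, both assertions follow if $\mathbb H^i(K)=0$ for $i<m$.

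View $K$ as a Koszul complex on $V\times\mathbb A^n_\xi$. Up to signs and a shift, its Serre dual is
$$K'=\big(\Omega^\bullet_V(\log\Delta)(\lceil A\rceil-\Delta)[\xi],\ \vartheta\wedge\big).$$
The $\mathbb H^i(K')$ are finite modules over the regular ring $O=\mathcal O(X)[\xi]=\mathcal O(T^*X)$. They vanish for $i>m$ by (2.1).

Their supports lie in the image of the zero locus of the logarithmic form $\vartheta$. At a zero, the restriction of $\vartheta$ to the stratum of $(V,\Delta)$ through that point vanishes. Cut the strata into finitely many pieces, each smooth over a smooth locally closed subvariety of $X$. The supports then lie in the union of the conormal bundles of these subvarieties, so they have codimension at least $n$. Therefore $\operatorname{Ext}^j_O(\mathbb H^i(K'),O)=0$ for $j<n$.

It follows that $\operatorname{Ext}^j_O(R\Gamma(K'),O)=0$ for $j<n-m$. Grothendieck duality for $V\times\mathbb A^n\to X\times\mathbb A^n$ gives
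$$\mathbb H^i(K)\cong\operatorname{Ext}_O^{\,i+n-2m}(R\Gamma(K'),O),$$
which vanishes for $i<m$. ∎

Equation (1.2) says that a certain form is exact on $U$. The next proposition shows that it remains exact when vanishing is prescribed along the boundary.

**Proposition 2.2.** *Let $H=\sum h_iE_i$ be a $\mathbb Q$-divisor on a log resolution $\tilde X$, nef over $X$, with $h_i\le\nu_i$ for all $i$. Let $a\in\mathbb Q^r\setminus Z(B_F)$. Then for some $\psi\in\mathcal O(X)[\xi]$, the class of $(1-f\psi)\,dx$ vanishes in $\mathbb H^n(\tilde X,C_a)$, where*
$$C_a=\Big(\Omega^\bullet_{\tilde X}(\log E)(-\lceil H\rceil)[\xi],\ \ d+\sum_j a_j\,d\log f_j\wedge+\ \vartheta\wedge\Big).$$

*Proof.* Since $\lceil h_i\rceil\le\nu_i$, the form $dx$ is a section of $C_a^n$. Since $X$ is smooth, there is an effective exceptional divisor whose negative is ample. Subtracting a small multiple of it from $H$ gives an ample $\mathbb Q$-divisor supported on $E$, with round-up $\lceil H\rceil$. So $\mathbb H^{n-1}(C_a)=0$ by Proposition 2.1.

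Define a complex $C$ over $k[\varepsilon]_{(\varepsilon)}$ in the same way, with $a$ replaced by $s=a+\varepsilon(1,\dots,1)$. The exact sequence $0\to C\xrightarrow{\varepsilon}C\to C_a\to0$ shows that $\mathbb H^n(C)$ is torsion free. It therefore injects into $\mathbb H^n(C\otimes k(\varepsilon))$.

Over $k(\varepsilon)$ the twisting divisor does not matter. Indeed, for an integral divisor $P=\sum p_iE_i$, consider the quotient of the complex twisted by $-P$ by the complex twisted by $-P-E_i$. Let $z$ be a local coordinate defining $E_i$. Contraction with $z\partial_z$ is a homotopy between zero and multiplication by
$$p_i+N_i\cdot a+\varepsilon\operatorname{ord}_{E_i}f\neq0,$$
so this quotient is acyclic. Pass to the limit over all pole orders. Since $U$ is affine, we find that $\mathbb H^n(C)$ injects into the top cohomology of $\Gamma(U,\Omega^\bullet_U)[\xi]\otimes k(\varepsilon)$.

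In that group, $F^{-s}\partial_i(gF^s)\,dx=-\xi_i\,g\,dx$ for every function $g$ on $U$. Iterating and using (1.2), we get $dx=f\psi\,dx$ there, with $\psi=\sum(-\xi)^\gamma g_\gamma$. Thus $(1-f\psi)dx$ vanishes in $\mathbb H^n(C)$. Now set $\varepsilon=0$. ∎

**Proof of Theorem B.** Let $\tilde X$ dominate $Y^c$, and let $H$ be the pullback of $\operatorname{div}(dx)+E^c$. It is nef. The number $\nu_i-h_i$ is the log discrepancy of $E_i$ for $(Y^c,E^c)$, so $h_i\le\nu_i$.

Let $S\subset\tilde X$ be the strict transform of a component of $E^c$. Then $h_S=\nu_S$, and $H|_S$ is nef and big over $X$. Suppose that $a\in\mathbb Q^r\setminus Z(B_F)$ satisfies $\ell_S(a)=0$.

The connection $d+\sum a_j\,d\log f_j$ on $\mathcal O(-\lceil H\rceil)$ has residue $\ell_S(a)=0$ along $S$. So it restricts to a connection on $\mathcal O_S(-L):=\mathcal O(-\lceil H\rceil)|_S$, with logarithmic poles along $\Delta_S=(E-S)|_S$. The Poincaré residue is a morphism of complexes from $C_a$ to $\Omega_S^{\bullet-1}(\log\Delta_S)(-L)[\xi]$. It sends $(1-f\psi)dx$ to $\operatorname{Res}(dx)$, which is a nonzero section because $h_S=\nu_S$. By Proposition 2.2, this section has class zero.

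Put $J=(\lceil H\rceil-H)|_S$. This is an effective divisor supported on $\Delta_S$, and $L-J$ is nef and big. By Kodaira's lemma and resolution, there are a projective birational morphism $\pi:V\to S$ from a smooth variety and an effective $\mathbb Q$-divisor $\Theta$ such that:

* $\Theta$ and $\pi^*\Delta_S$ are supported on an snc divisor $\Delta$;
* $A=\pi^*(L-J)-\delta\Theta$ is ample for all small rational $\delta>0$.

For small $\delta$ we have $\lceil A\rceil=\pi^*L-\lfloor\pi^*J\rfloor$. So $\pi^*\mathcal O_S(-L)\subset\mathcal O_V(-\lceil A\rceil)$, and the connection is logarithmic on the larger bundle too. Pulling back $\operatorname{Res}(dx)$ gives a nonzero section of $\Omega^{n-1}_V(\log\Delta)(-\lceil A\rceil)$ with class zero. This contradicts Proposition 2.1. ∎

## 3. Tame points

A **model** is a normal quasi-projective variety $Y$ with a birational morphism to $X$ that restricts to an open immersion $Y\setminus E\to U$. On any model, $E$ denotes the reduced zero locus of $f$. We take $K_Y=\operatorname{div}(dx)$, so that $K_Y+E=\sum\nu_iE_i$. Points need not be closed.

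A point $y\in E$ is **toric** if
$$\widehat{\mathcal O}_{Y,y}\cong\kappa(y)[[\sigma^\vee\cap M]]$$
for a lattice $M$ and a full-dimensional strictly convex rational cone $\sigma$, in such a way that $E$ is a union of toric divisors.

The **tame** points of models form the smallest class with the following two properties.

* **(T1)** A toric point is tame if all components of $E$ through it are good.
* **(T2)** A point $y$ is tame if there is a model, proper over an open neighbourhood of $y$, all of whose points over $y$ are tame.

**Proposition 3.1.** *If every point of $D\subset X$ is tame, the conclusions of Theorem A hold.*

*Proof.* (1) For a constructible subset $W\subset E$ of a model $Y$, define $Z^{\rm mot}_W$ by (1.1), using a log resolution of $Y$. It is additive in $W$. It is independent of the resolution, by the change of variables formula or by weak factorization.

We claim that for tame $y$ there is a dense open $W_y\subset\overline{\{y\}}$ such that conclusion (1) holds for all constructible $W\subset W_y$. By Noetherian induction, finitely many such sets cover $D$, so the claim suffices.

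In case (T2), finitely many sets $W_{y'}$ cover the fibre over $y$. By Chevalley's theorem they cover the preimage of a dense open subset of $\overline{\{y\}}$. The claim follows by additivity.

In case (T1), the divisors of the $f_j$ and of $dx$ are toric. So $N$ and $\nu$ extend to integral linear functions on $\sigma$, with $(N,\nu)=(0,1)$ on the primitive generators of rays not belonging to $E$. Let $Y_\sigma$ be the toric variety over $\mathbb Q$.

Use a log resolution that is functorial for regular morphisms [Te]. The resolutions of $Y$ and $Y_\sigma$ then agree over $\widehat{\mathcal O}_{Y,y}$, with the same numerical data. Hence, over a suitable $W_y$, the strata are products of $W_y$ with the strata over the fixed point of $Y_\sigma$. The contribution of the latter can be computed on a toric resolution. With $c=\dim\sigma$, this gives
$$Z^{\rm mot}_W=\mathbb L^{-n}[W]\cdot(\mathbb L-1)^c\sum_{v\in\sigma^\circ\cap M^\vee}\mathbb L^{-\nu(v)}T^{N(v)} .$$
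The factor after $[W]$ is evaluated in $\mathbb Z((\mathbb L^{-1}))[[T]]$, and lies in $\mathbb Z[\mathbb L^{\pm1}][[T]]$.

Triangulate $\sigma$ without adding rays. Each relatively open simplicial cone contributes a polynomial divided by $\prod(1-\mathbb L^{-\nu(v)}T^{N(v)})$, where $v$ runs over its at most $c$ primitive generators. Rays belonging to $E$ give good factors. The other rays give $1-\mathbb L^{-1}$, which cancels against $(\mathbb L-1)^c$. This proves the claim.

(2) Apply the virtual Poincaré polynomial to (1), with $\mathbb L\mapsto e^h$ and $T_j\mapsto e^{-hs_j}$, and expand in $h$. Then $Z^{\rm mot}_W$ becomes $Z^{\rm top}_W+O(h)$, and each factor of $\Pi$ becomes $h\ell(s)+O(h^2)$. An element of $\mathcal M_k[T]$ becomes a series whose coefficients are polynomials in $s$. So $Z_W^{\rm top}\prod\ell(s)$ is a polynomial.

(3) We show that each tame $k$-point of a model has a neighbourhood in $Y(k)$ such that the conclusion holds for all $\Phi$ supported there. Points off $E$ contribute no poles. Case (T2) follows from properness and a partition of unity.

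In case (T1), Artin approximation identifies $(Y,E,y)$ with the toric germ, $k$-analytically. The $f_j$ and $dx$ are monomial up to units, and units contribute locally constant factors. After triangulating without new rays and using a partition of unity, we may assume that $\sigma$ is simplicial.

There is then a finite monomial map $\mathbb A^n\to Y_\sigma$ whose coordinates correspond to the rays. The image of $(k^\times)^n$ has finite index in the group of $k$-points of the torus. Pull back by one translate of this map for each coset. Up to constants and monomials in the $q^{-s_j}$, the integral becomes a finite sum of integrals
$$\int_{k^n}\Psi(t)\prod_i\chi_i'(\operatorname{ac}t_i)\,|t_i|^{\ell_i(s)-1}|dt| .$$
Here $\Psi$ is Schwartz–Bruhat, and each $\ell_i$ is good or equal to $1$. Such an integral has denominator $\prod(1-q^{-\ell_i(s)})$. ∎

## 4. Charts

From now on $n=3$. A **chart** at $y\in E$ is a normal local ring $R$, graded by a finite abelian group, such that:

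* $R$ is finite over $R_0=\mathcal O_{Y,y}$ and has the same residue field $\kappa$;
* the dual diagonalizable group $G$ acts freely off the preimage of $E$.

The reduced preimage of $E$ is the *boundary*. Off it, $R$ is regular and $dx$ has no zeros. A boundary divisor has a form $\ell$, defined using $\nu=1+\operatorname{ord}(dx)$. This is a positive multiple of the form of its image in $Y$.

**Slices.** Suppose that near $y$ the model $Y$ is the quotient of a normal affine scheme $P$ by a diagonalizable group, acting with finite stabilizers and freely off $E$. Then we obtain a chart as follows.

Induce the action up to a split torus, so that the coordinate ring is graded by a lattice $M$. After localizing at $y$, the degrees of the homogeneous units form a sublattice $M_0$ of finite index. The quotient by all homogeneous nonunits is $\kappa[M_0]$. Choose homogeneous units whose degrees form a basis of $M_0$, and set them equal to $1$. The result is a chart $R$, graded by $M/M_0$. Étale locally, $P$ and $\operatorname{Spec}R$ agree up to smooth factors, and corresponding homogeneous functions agree up to units.

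We need three types of chart. In each, the functions $t$ or $t_i$ are homogeneous.

* **Regular:** the boundary is $t_1\cdots t_e=0$, where the $t_i$ are part of a regular system of parameters.
* **Du Val:** the boundary is $t=0$, and $R/t$ is a singular Du Val surface point.
* **Nodal:** the boundary is $t_1t_2=0$, where $t_1,t_2$ is a regular sequence and $R/(t_1,t_2)$ is a node of a curve.

A point with a regular chart is toric: complete the $t_i$ to homogeneous parameters and take the degree zero part. For a nodal chart, the equivariant Morse lemma with parameters gives
$$\widehat R=\kappa[[u,v,t_1,t_2]]/\big(Q(u,v)-g(t_1,t_2)\big).\tag{4.1}$$
The variables and the equation are homogeneous, and $Q$ is a nondegenerate quadratic form. The series $g$ defines the discriminant of the family $(t_1,t_2)$, so it is determined up to a unit. We have $g(0)=0$, and $g\neq0$ because $R$ is regular off the boundary.

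**Lemma 4.1.** *Let $Y$ be a $\mathbb Q$-factorial model with $(Y,E)$ lc. Let $y$ lie on exactly $e$ components $E_1,\dots,E_e$ of $E$.*

1. *If $e\ge2$, then $y$ has a regular or nodal chart in which $E_i$ pulls back to $\operatorname{div}(t_i)$.*
2. *If $(Y,E)$ is dlt and $e\geq 1$, then $y$ has a regular or Du Val chart.*

*Proof.* Take a slice of the spectrum of $\bigoplus_{m\in\mathbb Z^e}\mathcal O_Y(\sum m_iE_i)$. The resulting chart is étale wherever the $E_i$ are Cartier, hence in codimension one. Each $E_i$ pulls back to $\operatorname{div}(t_i)$ for a homogeneous $t_i$.

The pair $(\operatorname{Spec}R,\sum\operatorname{div}t_i)$ is lc [KM, 5.20], and the canonical divisor $\sum(\nu_i-1)\operatorname{div}t_i$ is principal. Since $R$ is regular off the boundary, it is klt. So it is Cohen–Macaulay and Gorenstein.

We use adjunction in the following form [K2, 2.3]. If $(V,\operatorname{div}t+\Delta)$ is semi-log canonical and $V$ is Cohen–Macaulay, then $(\operatorname{div}t,\Delta|_{\operatorname{div}t})$ is semi-log canonical. Apply this repeatedly. A semi-log canonical curve is nodal, and its Cartier boundary consists of reduced smooth points. So for $e\ge2$ the ring $R/(t_1,\dots,t_e)$ is a field, a discrete valuation ring or a node. This proves (1).

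In the nodal case the two branches of the node are, étale locally, lc centres. Their intersection is then an lc centre, and hence so is $y$. For a dlt threefold pair, a closed point that is an lc centre lies on three components. So the nodal case does not occur in (2).

Finally, let $(Y,E)$ be dlt and $e=1$. Then $(Y,E)$ is plt near $y$, and so is the chart. Thus $R/t_1$ is normal, klt and Gorenstein, of dimension at most two. It is regular or Du Val. ∎

## 5. Du Val charts

Let $\Gamma\subset SL_2(\mathbb C)$ be finite and nontrivial. Write
$$V_0=\mathbb C^2/\Gamma=\{g_0(z_1,z_2,z_3)=0\},$$
where the $z_i$ are invariants of degrees $w_i$, and $g_0$ has weighted degree $d=w_1+w_2+w_3-2$. Let $m_j$ be a monomial basis of the Jacobian algebra of $g_0$. All $m_j$ have weighted degree less than $d$.

For $(c_j)\ne0$, consider the noncentral fibre
$$V=\{g_0+\textstyle\sum c_jm_j=0\}\subset\mathbb C^3$$
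of the miniversal deformation. It has at worst Du Val singularities, each of smaller Milnor number than $V_0$ [Sl]. Let $\omega$ be its residue $2$-form. The next lemma is a known property of the period map of this deformation; we include a direct proof.

**Lemma 5.1.** *There is a compact $2$-cycle $\gamma$ in $V_{\rm reg}$ with $\int_\gamma\omega\ne0$.*

*Proof.* The surface $V$ is affine with quotient singularities. So its cohomology is computed by global algebraic reflexive forms [DB, §5]. The map $H^2(V,\mathbb C)\to H^2(V_{\rm reg},\mathbb C)$ is injective, because the links are rational homology spheres.

If all periods vanish, then $\omega=d(\iota_\theta\omega)$ for a derivation $\theta$ of $\mathcal O(V)$. For the Poisson bracket of $\omega$ this reads
$$\theta\{\alpha,\beta\}-\{\theta\alpha,\beta\}-\{\alpha,\theta\beta\}=-\{\alpha,\beta\}.\tag{5.1}$$

Filter $\mathcal O(V)$ by weighted degree. The associated graded Poisson algebra is $\mathcal O(V_0)$, with bracket of degree $-2$. Suppose that $\theta$ raises the filtration by at most $j\ge0$. Its symbol of degree $j$ lifts to a homogeneous $\Gamma$-invariant vector field on $\mathbb C^2$.

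By (5.1), this field has divergence $0$ if $j>0$, and divergence $1$ if $j=0$. So it is Hamiltonian if $j>0$, and Hamiltonian plus half the Euler field if $j=0$. In both cases the Hamiltonian is invariant. Lift it to $\mathcal O(V)$ and subtract its Hamiltonian field from $\theta$. This preserves (5.1).

After finitely many steps, $\theta$ preserves the filtration and acts on the $i$-th graded piece as $i/2$. Its eigenspaces then split the filtration multiplicatively, so $V\cong V_0$. This contradicts the drop in Milnor number. ∎

**Proposition 5.2.** *A point $y$ with a Du Val chart whose boundary is good is tame.*

*Proof.* We use induction on the Milnor number of $R/t$.

*Step 1: a normal form.* After a finite Galois extension of $\kappa$, the ring $\widehat R/t$ consists of the $\Gamma$-invariant power series in two variables. Consider the derivations whose lift to the plane is the Euler field plus terms of higher order. They form a nonempty affine space, stable under $G$ and under the Galois group.

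Averaging gives one that is $G$-invariant and defined over $\kappa$. It has no resonances, so it is formally linearizable. Its eigenspaces give a presentation $\widehat R/t=\kappa[[z]]/(g_0)$, with $z_i$ and $g_0$ homogeneous both for the weights and for $G$.

Lift the $z_i$ to write $\widehat R=\kappa[[z,t]]/(g)$, with $g(z,0)=g_0$. Successive $G$-equivariant substitutions $z_i\mapsto z_i-t^j\alpha_i(z)$ remove the terms lying in the Jacobian ideal. We arrive at
$$g=g_0+\sum c_j(t)m_j,\qquad c_j(0)=0.$$
Not all $c_j$ vanish, because $R$ has at worst an isolated singularity.

Give $z_i$ weight $pw_i$ and $t$ weight $q$. Choose the positive integers $p,q$ so that every term of $g$ has weight at least $pd$, with equality for some term involving $t$. Let $g_{\rm in}$ be the part of weight $pd$. Over $\mathbb C$, the surface $V=\{g_{\rm in}(z,1)=0\}$ is as in Lemma 5.1. By approximating to high order, we may take the $z_i$ to be homogeneous elements of $R$, without changing $g_{\rm in}$.

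*Step 2: the weighted blow-up.* Put $z_i'=z_i\tau^{-pw_i}$ and $t'=t\tau^{-q}$ in $R[\tau^{\pm1}]$, and let
$$P=\operatorname{Spec}R[\tau,z',t']\setminus\{z'=t'=0\}.$$
The divisor $\tau=0$ is the reduced irreducible hypersurface $\{g_{\rm in}(z',t')=0\}\setminus\{0\}$. So $P$ is normal. The quotient $P/(G\times\mathbb G_m)$ is projective over $\operatorname{Spec}\mathcal O_{Y,y}$ and an isomorphism off $y$. It extends to a model $Y_1$ with one new divisor $S$.

The boundary of $P$ is $\tau t'=0$, and the points over $y$ are those with $\tau=0$.

* The subscheme $\tau=t'=0$ is $\{g_0=0\}\setminus\{0\}$, which is smooth. Slices there are regular charts.
* Where $t'\ne0$, the divisor $\tau=0$ is étale locally $V\times\mathbb G_m$. Slices there are regular charts, or Du Val charts of smaller Milnor number.

By induction, it remains to show that $S$ is good.

*Step 3: $S$ is good.* Work analytically over $\mathbb C$. The hypersurface $t'=1$ in $P$ is a ramified cover of an open subset of $Y_1$. Its equation is
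$$\tau^{-pd}g(\tau^{pw}z',\tau^q)=0 .$$
Let $\omega_\tau$ be the residue form on the fibre over $\tau$. The fibre over $0$ is $V$, and $\omega_0=\omega$. On the germ of the chart, the $f_j$ and $dx$ have divisors supported on $t=0$. Hence
$$f_j=h_j\tau^{N_j},\qquad dx=h_0\,\tau^{\nu}\,d\log\tau\wedge\omega_\tau ,$$
where the $h_j$ are units pulled back from that germ. The form $\ell=\nu+N\cdot s$ is a multiple of $\ell_S$.

Let $a$ be a rational zero of $\ell$. Since $N\cdot a=-\nu$ is an integer, $F^a$ has a single-valued branch. We have $F^adx=h\,d\log\tau\wedge\omega_\tau$, where $h$ is a nonzero constant $h(y)$ along $\tau=0$.

The function $\tau$ is a submersion near the cycle $\gamma$ of Lemma 5.1. Moving $\gamma$ over the circle $|\tau|=\delta$ gives a $3$-cycle $\Sigma_\delta$ that maps to $U$. For every $\psi\in\mathcal O(X)$,
$$\lim_{\delta\to0}\int_{\Sigma_\delta}(1-f\psi)F^adx=2\pi i\,h(y)\int_\gamma\omega\ne0 .$$
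If $a\notin Z(B_F)$, then (1.2) gives $(1-f\psi)F^adx=d(F^a\eta)$ for some $\psi$ and some $2$-form $\eta$ on $U$. This contradicts Stokes' theorem. ∎

**Corollary 5.3.** *Let $Y$ be a model with $(Y,E)$ lc, and let $y\in E$. If the forms of all components through $y$ are proportional to one good form, then $y$ is tame.*

*Proof.* Let the good form be $\nu+N\cdot s$. Near $y$ we have $\operatorname{div}f_j=(N_j/\nu)(K_Y+E)$ for every $j$. A crepant $\mathbb Q$-factorial dlt modification of this neighbourhood is a model on which the same equalities hold. So all its boundary components are good. Apply Lemma 4.1(2) and Proposition 5.2. ∎

## 6. Nodal charts

The pair $(Y^c,E^c-\delta\operatorname{div}f)$ is klt for small $\delta>0$, because $Y^c\setminus E^c=U$ is smooth. So $Y^c$ has a small $\mathbb Q$-factorialization. **In this section $Y$ denotes this model.** It is projective over $X$, the pair $(Y,E)$ is lc, and $K_Y+E$ is nef over $X$. All components of $E$ are good by Theorem B.

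Fix a point $y\in Y$ with a nodal chart as in Lemma 4.1(1), with equation (4.1). Let $\ell_i=\nu_i+N_i\cdot s$ be the form of $E_i$, for $i=1,2$. Analytically over $\mathbb C$ the equation is $uv=g(t_1,t_2)$, and
$$f_j=(\text{unit})\,t_1^{N_{1j}}t_2^{N_{2j}},\qquad dx=(\text{unit})\,t_1^{\nu_1}t_2^{\nu_2}\,d\log t_1\wedge d\log t_2\wedge d\log u .\tag{6.1}$$

**Proposition 6.1.** *If $(p_1,p_2)\in\mathbb Z_{>0}^2$ is normal to a compact edge of the Newton polygon of $g$, then $p_1\ell_1+p_2\ell_2$ is good.*

*Proof.* Suppose that $a\notin Z(B_F)$ is a rational zero of this form. Put $\beta_i=\ell_i(a)$. These numbers are nonzero because the $\ell_i$ are good, and $p_1\beta_1+p_2\beta_2=0$. By symmetry assume $\beta_1>0$.

*A primitive with controlled growth.* Let $Y^\circ\subset Y$ be the open set where $Y$ and $E$ are smooth. Take a log resolution $\tilde X\to Y$ that is an isomorphism over $Y^\circ$. Apply Proposition 2.2 to the pullback $H$ of $K_Y+E$, and set $\xi=0$. The Dolbeault resolution gives
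$$(1-f\psi)F^adx=d(F^a\eta)\quad\text{on }U,\tag{6.2}$$
where $\psi\in\mathcal O(X)$, and $\eta$ is a sum of smooth $(0,j)$-forms on $\tilde X(\mathbb C)$ with values in $\Omega^{2-j}(\log E)(-\lceil H\rceil)$. In particular, near a point of $E_1\cap Y^\circ$, the form $F^a\eta$ is $t_1^{\beta_1}$ times a smooth logarithmic form.

*A relative cycle.* By Newton–Puiseux, the curve $g=0$ has a branch $(\varphi(\tau),\tau^e)$ with $(\operatorname{ord}\varphi,e)$ proportional to $(p_1,p_2)$. For $0<\delta\ll c\ll1$, define two parametrized $3$-chains in the chart:
$$\Sigma:\quad t=(\lambda\varphi(\tau),\tau^e),\quad v=g(t)/u,\qquad 0<\lambda\le1,\ \ |\tau|=\delta,\ \ |u|=c;$$
$$\Sigma':\quad t=(\varphi(\tau),\tau^e),\quad v=0,\qquad |\tau|=\delta,\ \ |u|\le c .$$
Both map to $U$, and they glue along $\lambda=1$. The function $F^a$ has a single-valued branch on the glued parameter space, because its exponent in $\tau$ is the integer $-(\nu_1\operatorname{ord}\varphi+\nu_2e)$.

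The limiting torus $\lambda=0$ maps into $E_1\cap Y^\circ$. Indeed, the preimage of $Y\setminus Y^\circ$ in the chart has dimension at most one. For small $c$, those of its components that are not contained in $t_2=0$ miss the circle $\{|u|=c,\ v=t_1=t_2=0\}$. The torus is close to this circle, and $t_2\neq0$ on it.

Apply Stokes' theorem to (6.2) on $(\Sigma\cap\{\lambda\ge\lambda_0\})\cup\Sigma'$. The boundary term is $O(\lambda_0^{\beta_1})$, which tends to zero with $\lambda_0$. The chain $\Sigma'$ lies in a complex surface, so holomorphic $3$-forms vanish on it. Hence
$$\int_\Sigma(1-f\psi)F^adx=0 .$$

*The period.* By (6.1) and the equality $\beta_1\operatorname{ord}\varphi+\beta_2e=0$, the integrand on $\Sigma$ is
$$h(u,v,t)\,h'(\tau)\,\lambda^{\beta_1}\,d\log\lambda\wedge d\log\tau\wedge d\log u,$$
where $h$ and $h'$ are holomorphic units. Take the residue at $\tau=0$, where $t=0$ and $v=0$. Then take the residue at $u=0$, and integrate over $\lambda$. The result is
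$$\pm(2\pi i)^2\,h(0)\,h'(0)/\beta_1\ne0,$$
a contradiction. ∎

**Proposition 6.2.** *The point $y$ is tame.*

*Proof. Step 1: modifying the base.* Let $B\to\mathbb A^2_t$ be the toric modification given by the normal fan of the Newton polygon of $g$. The scheme $\operatorname{Spec}R\times_{\mathbb A^2}B$ is a flat family of nodal curves over $B$ with smooth generic fibre, so it is normal. Its quotient by $G$ extends to a model $Y_1$, projective over a neighbourhood of $y$.

Each boundary divisor of this family dominates a toric divisor of $B$, say with primitive vector $(p_1,p_2)$. The family is smooth at its generic point. By (6.1), its form is $p_1\ell_1+p_2\ell_2$. So all boundary components of $Y_1$ are good, by Proposition 6.1 and Theorem B.

The same formula shows that $K_{Y_1}+E$ is the pullback of $K_Y+E$. Thus $(Y_1,E)$ is lc.

Let $y_1\in Y_1$ lie over $y$. If $y_1$ does not lie over a torus-fixed point of $B$, all components through it have proportional forms. It is then tame by Corollary 5.3.

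*Step 2: the fixed points.* Suppose that $y_1$ lies over the fixed point of the cone with primitive generators $p,p'$. The substitution $t_i=\theta_1^{2p_i}\theta_2^{2p_i'}$ presents this affine piece of $B$ as a quotient of $\mathbb A^2_\theta$. So near $y_1$, the model $Y_1$ is the quotient of
$$P=\operatorname{Spec}R\times_{\mathbb A^2_t}\mathbb A^2_\theta$$
by a finite diagonalizable group acting freely off the boundary.

The cone corresponds to a vertex of the Newton polygon. So at the point over $y_1$, the equation of $P$ is
$$Q(u,v)=h(\theta)\,w^2,$$
where $h$ is a unit and $w$ is a nonconstant monomial in $\theta$.

Near this point, let $P_1\to P$ be the blow-up of $(u,v,w)$. This ideal is algebraic and homogeneous, because $(u,v)$ defines the critical scheme of $P\to\mathbb A_\theta^2$. The blow-up is an isomorphism off the boundary. Its fibre over the point is the conic $Q(\bar u,\bar v)=h(0)\bar w^2$.

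Where $\bar w\ne0$, the equation of $P_1$ is $Q(u',v')=h(\theta)$. This is smooth over $\mathbb A^2_\theta$, so slices there are regular charts.

To examine the points with $\bar w=0$, extend scalars and write the equation as $uv=w^2$. In the affine piece $w=uw'$, $v=uw'^2$, the equation of $P_1$ is
$$uw'=w(\theta).\tag{6.3}$$
The other piece is symmetric. Thus $P_1$ is again a normal family of nodal curves over $\mathbb A^2_\theta$, with relative dualizing sheaf generated by $d\log u$. By (6.1), its boundary divisors have the same forms as those of $P$, so they are good.

A slice at a point with $\bar w=0$ is a nodal chart. By (6.3), its discriminant is a monomial times a unit; rescaling the $\theta_i$ by units does not change the shape of (6.3). One branch of the node is contracted by $P_1\to P$ and the other is not. So each branch is defined over the residue field $\kappa_1$ and is stable under the group. The completed chart is therefore
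$$\kappa_1[[u,v,\theta_1,\theta_2]]/(uv-\text{a monomial in }\theta),$$
with homogeneous variables and equation. This is the completed algebra of a saturated monoid, and so is its degree zero part. The boundary $\theta_1\theta_2=0$ is toric.

Hence all points over $y_1$ in the quotient of $P_1$ satisfy (T1), and $y_1$ is tame. By (T2), so is $y$. ∎

**Proof of Theorem A.** Let $y\in E\subset Y$. If $y$ lies on only one component, it is tame by Corollary 5.3. Otherwise it has a regular or nodal chart, by Lemma 4.1(1). It is then tame by (T1) or by Proposition 6.2. Since $Y\to X$ is proper, every point of $D$ is tame. Apply Proposition 3.1. ∎

## References

[ACLM] E. Artal Bartolo, P. Cassou-Noguès, I. Luengo, A. Melle Hernández, *Monodromy conjecture for some surface singularities*, Ann. Sci. ENS 35 (2002).

[AGGL] E. Artal Bartolo, P. D. González Pérez, M. González Villa, E. León Cardenal, *Denef–Loeser zeta functions of suspensions and Lê–Yomdin singularities*, arXiv:2604.24523.

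[AMPW] D. Arapura, K. Matsuki, D. Patel, J. Włodarczyk, *A Kawamata–Viehweg type formulation of the logarithmic Akizuki–Nakano vanishing theorem*, arXiv:1806.01137.

[BSZ] N. Budur, Q. Shi, H. Zuo, *The monodromy conjecture for remarkable poles*, arXiv:2611.30999.

[Bu] N. Budur, *Bernstein–Sato ideals and local systems*, Ann. Inst. Fourier 65 (2015).

[BV] D. Bath, W. Veys, *The Strong Monodromy Conjecture for a class of homogeneous polynomials in three variables*, arXiv:2602.20922.

[BVWZ] N. Budur, R. van der Veer, L. Wu, P. Zhou, *Zero loci of Bernstein–Sato ideals*, Invent. Math. 225 (2021).

[DB] P. Du Bois, *Complexe de de Rham filtré d'une variété singulière*, Bull. SMF 109 (1981).

[DL1] J. Denef, F. Loeser, *Caractéristiques d'Euler–Poincaré, fonctions zêta locales et modifications analytiques*, J. Amer. Math. Soc. 5 (1992).

[DL2] J. Denef, F. Loeser, *Motivic Igusa zeta functions*, J. Algebraic Geom. 7 (1998).

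[DY] D. Davis, R. Yang, *Multivariate V-filtrations and the Strong Monodromy Conjecture for hyperplane arrangements*, arXiv:2605.25314.

[Es] A. Esterov, *The monodromy conjecture for high order poles, and norms of residue antiderivatives*, arXiv:2610.22111.

[K1] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge, 2013.

[K2] J. Kollár, *Families of Varieties of General Type*, Cambridge, 2023.

[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.

[L1] F. Loeser, *Fonctions d'Igusa p-adiques et polynômes de Bernstein*, Amer. J. Math. 110 (1988).

[L2] F. Loeser, *Fonctions d'Igusa p-adiques, polynômes de Bernstein, et polyèdres de Newton*, J. Reine Angew. Math. 412 (1990).

[LV] A. Lemahieu, L. Van Proeyen, *Monodromy conjecture for nondegenerate surface singularities*, Trans. AMS 363 (2011).

[NX] J. Nicaise, C. Xu, *Poles of maximal order of motivic zeta functions*, Duke Math. J. 165 (2016).

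[OX] Y. Odaka, C. Xu, *Log-canonical models of singular pairs and its applications*, Math. Res. Lett. 19 (2012).

[Sa] M. Saito, *Strong monodromy conjecture for defining polynomials of projective hypersurfaces having only weighted homogeneous isolated singularities*, arXiv:2602.24153.

[Sl] P. Slodowy, *Simple Singularities and Simple Algebraic Groups*, Lecture Notes in Math. 815, 1980.

[Ta] S. Tan, *The Multivariable Strong Monodromy Conjecture for Plane Curves*, arXiv:2608.26087.

[Te] M. Temkin, *Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case*, Duke Math. J. 161 (2012); *Functorial desingularization over* $\mathbb Q$*: boundaries and the embedded case*, Israel J. Math. 224 (2018).

[Ve] W. Veys, *Zeta functions for curves and log canonical models*, Proc. London Math. Soc. 74 (1997).

[W1] L. Wu, *Riemann–Hilbert correspondence for Alexander complexes*, arXiv preprint, 2021.

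[W2] L. Wu, *The strong monodromy conjecture for hyperplane arrangements*, arXiv:2605.25335.
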